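# The Verlinde Series of Hilbert Schemes of Points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Verlinde numbers of the Hilbert schemes of points of every smooth projective surface. The missing ingredient was the universal series attached to $K^2$, which we express as a finite product. This proves a conjecture of Göttsche–Mellit and the algebraicity conjecture of Marian–Oprea–Pandharipande. More generally, we evaluate the generating series of any multiplicative tautological class. The proof compares two decompositions of a weighted sum over partitions with an addable box and solves the resulting relation to second order.

## 1. Introduction

Let $X$ be a smooth complex projective surface with canonical class $K$, and put $\chi=\chi(\mathcal O_X)$. A class $M\in K^0(X)$ has a tautological class $M^{[n]}$ on the Hilbert scheme $X^{[n]}$. Set $E=\det\mathcal O_X^{[n]}$ and, for a line bundle $L$, set $L_n=\det L^{[n]}\otimes E^{-1}$. Ellingsrud, Göttsche and Lehn [EGL] showed that the *Verlinde series* has the form

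$$
\sum_{n\ge0} w^n\chi(X^{[n]},L_n\otimes E^r)=(1-y)^{\chi(L)}\left(\frac{(1-y)^{r^2}}{1-r^2y}\right)^{\chi/2}A_r^{\,LK-K^2/2}\,B_r^{\,K^2},\tag{1}
$$

where $w=-y(1-y)^{r^2-1}$ and the power series $A_r,B_r$ depend only on $r$. Both equal $1$ for $|r|\le1$, and Serre duality gives $A_{-r}=A_r^{-1}$ and $B_{-r}=B_r$. Their determination was left open in [EGL]. Göttsche and Mellit [GM] found $A_r$. In this paper we find $B_r$.

**Main Result** (Theorem 6.1). *Let $r\ge2$. Let $\alpha_1,\dots,\alpha_{r-1}$ be the solutions of*
$$\alpha^{r-1}=y\,(1+\alpha+\dots+\alpha^{r-1})^2$$
*that vanish at $y=0$, and put $\zeta_i=\alpha_i+\alpha_i^2+\dots+\alpha_i^r$. Then*
$$
A_r=\prod_i(1+y\zeta_i)^{-1},\qquad B_r=A_r^{1/2}\prod_{i\le j}(1-y\zeta_i\zeta_j).\tag{2}
$$

As a consequence we obtain the formula conjectured in [GM]:
$$
(B_rA_r^{\,r})^8=\frac{(1-r^2y)^3}{(1-y)^{3r^2}}\prod_{i,j}(1-\alpha_i\alpha_j)^2\prod_{i\ne j}(1-\alpha_i^r\alpha_j^r)^2.\tag{3}
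$$

The closest earlier work is [GM]. It settles all surfaces with $K^2=0$, and it proves the correspondence between Verlinde and Segre series predicted in [Jo, MOP2]. To our knowledge, $B_r$ had been established only for $|r|\le3$. The cases $|r|=2,3$ come through that correspondence from Lehn's formula [MOP1, Vo] and from the rank two Segre formula of [MOP2]. Algebraicity of all the Segre and Verlinde series was conjectured in [MOP2].

Formula (2) is one instance of a general statement.

**Interpretation** (Theorem 5.3). *For any product of multiplicative classes of tautological sheaves, on any surface, the generating series of Euler characteristics is given in closed form by the Laurent coefficients of explicit functions on a rational curve. If the multiplicative classes are defined by rational functions, the series is algebraic.*

This also supplies the undetermined $K^2$ factor of the two-variable series of [GM].

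Our trace relation has a parallel in Mickler's work [Mi1] on the Nazarov–Sklyanin Lax operator. Its eigenfunctions are indexed by pairs $(\lambda,s)$ of a partition and an addable box, and the eigenvalue is the content of $s$. Mickler sorts this basis by $\lambda$, by $\lambda+s$ and by the eigenvalue, and compares the resulting traces. This turns sums over partitions into products of spectral factors. He interprets the outcome as a Whittaker condition for the Gaiotto state twisted by a product of contents. The Macdonald version of the eigenbasis is constructed in [Mi2].

Tautological series are pairings of Gaiotto states twisted by an *arbitrary* content product, so a similar comparison applies to them. We need only its one-box case. The relation obtained is not new: it rests on Kerov's formulae [Ke] and is a form of Nekrasov's Dyson–Schwinger equation [Ne]. Our contribution is to solve it through second order in both equivariant parameters and to integrate the solution in closed form. This step is modelled on the one-cut expansion of $\beta$-ensembles [Ch]. Related partition sums with $\varepsilon_1+\varepsilon_2=0$ were expanded in [Ey], but that specialization loses the $K^2$ term.

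### 1.1. Organization of the paper

Section 2 fixes notation. Section 3 proves the trace relation and reduces the problem to four coefficients of a local free energy. Section 4 solves the relation on a rational curve. Section 5 integrates the solution and proves the general theorem. Section 6 specializes to the Verlinde and Segre series. The Appendix deduces (3) from (2).

## 2. Preliminaries

### 2.1. Partitions and spectral factors

Put
$$\varepsilon=\varepsilon_1+\varepsilon_2,\quad \sigma=\varepsilon_1\varepsilon_2,\quad q=e^{\varepsilon_1},\quad t=e^{\varepsilon_2},\quad u=e^x,\quad \operatorname{sh}x=e^{x/2}-e^{-x/2}.$$
We write $O(k)$ for terms of total degree at least $k$ in $\varepsilon_1,\varepsilon_2$.

The content of a box $s=(i,j)$, $i,j\ge0$, is measured at its centre: $[s]=(i+\frac12)\varepsilon_1+(j+\frac12)\varepsilon_2$. Arms $a$ run in the $i$ direction and legs $l$ in the $j$ direction. Let $\mathcal A_\lambda$ and $\mathcal R_\lambda$ be the sets of addable and removable boxes of $\lambda$. Define
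$$
\mathsf n_\lambda=\prod_{s\in\lambda}\operatorname{sh}\big((a+1)\varepsilon_1-l\varepsilon_2\big)\operatorname{sh}\big((l+1)\varepsilon_2-a\varepsilon_1\big).
$$

The trigonometric form of the spectral factor $\mathcal Y_\lambda$ of [Mi1] is
$$
Y_\lambda(x)=\operatorname{sh}x\prod_{s\in\lambda}N(x-[s])=\frac{\prod_{s\in\mathcal A_\lambda}\operatorname{sh}(x-[s]+\varepsilon/2)}{\prod_{s\in\mathcal R_\lambda}\operatorname{sh}(x-[s]-\varepsilon/2)},
$$
where
$$
N(x)=\frac{\operatorname{sh}(x+\frac{\varepsilon_1-\varepsilon_2}2)\operatorname{sh}(x-\frac{\varepsilon_1-\varepsilon_2}2)}{\operatorname{sh}(x+\frac\varepsilon2)\operatorname{sh}(x-\frac\varepsilon2)}.
$$
Since $(\log\operatorname{sh})''=-1/\operatorname{sh}^2$, we have
$$
\log N(x)=\int_{-\varepsilon_1/2}^{\varepsilon_1/2}\int_{-\varepsilon_2/2}^{\varepsilon_2/2}\frac{d\xi_2\,d\xi_1}{\operatorname{sh}^2(x-\xi_1-\xi_2)}=\sigma\Big(\frac1{\operatorname{sh}^2x}+O(2)\Big).\tag{4}
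$$

At the torus fixed point $\lambda$ of $(\mathbb C^2)^{[n]}$, the fibre of $\mathcal O^{[n]}$ has character $\mathsf B_\lambda=\sum_{(i,j)\in\lambda}q^it^j$. The cotangent space has character [Na, Ch. 5]
$$
\mathsf T_\lambda=\sum_{s\in\lambda}(q^{a+1}t^{-l}+q^{-a}t^{l+1})=\mathsf B_\lambda^*+qt\,\mathsf B_\lambda-(1-q)(1-t)\mathsf B_\lambda\mathsf B^*_\lambda,\tag{5}
$$
where $*$ inverts $q$ and $t$.

### 2.2. The local series

For $V$ holomorphic near $0$, write $V(\lambda)=\sum_{s\in\lambda}V([s])$. Define the formal series in $w$
$$
Z_V=\sum_\lambda \frac{w^{|\lambda|}e^{V(\lambda)}}{\mathsf n_\lambda},\qquad \langle f\rangle=\frac1{Z_V}\sum_\lambda \frac{w^{|\lambda|}e^{V(\lambda)}}{\mathsf n_\lambda}f_\lambda,\qquad \mathcal F_V=\sigma\log Z_V .
$$
We write $\delta\mathcal F(g)$ for the derivative with respect to $V$ in the direction $g$, and $\theta=w\,\partial_w$. Thus $\delta\mathcal F(g)=\sigma\langle g(\lambda)\rangle$ and $\theta\mathcal F=\delta\mathcal F(1)$.

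The symbol $\operatorname{Res}$ without a subscript denotes $\frac1{2\pi i}\int dx$ over a fixed small circle about $x=0$. It is applied to each coefficient of $w$, with $\varepsilon_1,\varepsilon_2$ so small that the contents involved lie inside the circle. An expansion is *pole-free* if all its coefficients are holomorphic at $x=0$.

### 2.3. Tautological series

Let $M_1,\dots,M_d\in K^0(X)$, and let $\varphi_1,\dots,\varphi_d$ be convergent power series vanishing at $0$. Let $\Phi_j$ be the multiplicative characteristic class that equals $e^{\varphi_j(c_1)}$ on line bundles. Our object of study is
$$
Z_X=\sum_{n\ge0} w^n\int_{X^{[n]}}\operatorname{td}(X^{[n]})\prod_j\Phi_j(M_j^{[n]}).\tag{6}
$$
Decompose by cohomological degrees $0,2,4$:
$$
\sum_j\operatorname{ch}(M_j)\,e^{-K/2}\,\varphi_j(x)=V(x)+V^{\mathrm I}(x)+V^{\mathrm{II}}(x).\tag{7}
$$
Classes of degree $4$ are identified with their integrals.

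We use the universality theorem [EGL, §4]. For fixed ranks, each coefficient of (6) is a universal polynomial in the numbers
$$c_1(M_i)c_1(M_j),\quad c_1(M_j)K,\quad c_2(M_j),\quad K^2,\quad c_2(X).$$
Since $Z_X$ is multiplicative under disjoint unions, $\log Z_X$ is linear in these numbers. It is therefore determined by the cases where $X$ is $\mathbb P^2$ or $\mathbb P^1\times\mathbb P^1$ and the $M_j$ are integer combinations of line bundles.

## 3. Two Decompositions

### 3.1. The trace relation

For $s\in\mathcal A_\lambda$ put $\tau_\lambda^s=\operatorname{Res}_{x=[s]}Y_\lambda(x-\varepsilon/2)^{-1}$. The next lemma is the trigonometric form of the norm ratio identity in [Mi1, §3].

**Lemma 3.1.** *We have* $\ \mathsf n_{\lambda+s}^{-1}\operatorname{Res}_{x=[s]}Y_{\lambda+s}(x+\varepsilon/2)=\mathsf n_\lambda^{-1}\tau_\lambda^s$.

*Proof.* Let $b_s=e^{[s]-\varepsilon/2}$ and
$$\mathsf D_\lambda=1-(1-q)(1-t)\mathsf B_\lambda=\sum_{s'\in\mathcal A_\lambda}b_{s'}-qt\sum_{s'\in\mathcal R_\lambda}b_{s'}.$$
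By (5),
$$\mathsf T_{\lambda+s}-\mathsf T_\lambda=(b_s^{-1}\mathsf D_\lambda-1)+(qt\,b_s\mathsf D^*_{\lambda+s}+1).$$
Neither bracket contains the trivial character. Apply the map that sends $e^c$ to $\operatorname{sh}c$ and sums to products. The left side becomes $\mathsf n_{\lambda+s}/\mathsf n_\lambda$. The first bracket has equally many positive and negative terms, so it becomes $1/\tau_\lambda^s$. The second becomes the residue in the statement. ∎

**Proposition 3.2** (Trace relation). *With $P=-we^{V(x)}$, the series*
$$\big\langle Y(x+\varepsilon/2)\big\rangle+P\,\big\langle Y(x-\varepsilon/2)^{-1}\big\rangle\tag{8}$$
*is pole-free.*

*Proof.* For a holomorphic test function $g$, form the weighted trace over the labels of the Lax eigenbasis,
$$\operatorname{Tr}(g)=\frac1{Z_V}\sum_{(\lambda,s)}g([s])\,w^{|\lambda|+1}e^{V(\lambda+s)}\frac{\tau_\lambda^s}{\mathsf n_\lambda}.$$
Sorting by $\lambda$ gives $-\operatorname{Res}\,gP\langle Y(x-\varepsilon/2)^{-1}\rangle$. Sorting by $\lambda+s$ and using Lemma 3.1 gives $\operatorname{Res}\,g\langle Y(x+\varepsilon/2)\rangle$. Hence (8) has zero residue against every $g$. ∎

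### 3.2. The free energy

Regularity statements like the following are known (see [GM]). The trace relation gives a short proof.

**Lemma 3.3.** *Each coefficient of $w$ in $\mathcal F_V$ is a power series in $\varepsilon_1,\varepsilon_2$.*

*Proof.* Write $V=\sum t_kx^k$. The coefficient $\mathcal F^{(n)}$ of $w^n$ expands into components homogeneous in $(\varepsilon_1,\varepsilon_2)$, each lying in $e^{nt_0}\mathbb Q(\varepsilon_1,\varepsilon_2)[t_1,t_2,\dots]$. We show by induction on $n$ that they are polynomial in $\varepsilon_1,\varepsilon_2$. We have
$$
\langle Y(x)^{\pm1}\rangle=(\operatorname{sh}x)^{\pm1}\exp\frac{\mathcal F_{V\pm\log N(x-\,\cdot\,)}-\mathcal F_V}{\sigma}.\tag{9}
$$
By (4), $\log N$ is divisible by $\sigma$. So the inductive hypothesis makes the second term of (8) a power series in $\varepsilon_1,\varepsilon_2$ through order $w^n$.

Take $g=e^{x/2}$ in the trace relation. The function $u^{1/2}Y_\lambda$ is rational in $u$. It equals $-1$ at $u=0$, and its polynomial part at infinity is $u-\mathsf D_\lambda$. Hence
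$$\operatorname{Res}\,e^{x/2}Y_\lambda(x)=1-\mathsf D_\lambda=(1-q)(1-t)\mathsf B_\lambda.$$
It follows that the coefficient of $w^n$ in $\sigma\langle\sum_se^{[s]}\rangle$ is a power series. This coefficient is
$$\Big(n+\sum_{k\ge1}\tfrac1{k!}\,\partial_{t_k}\Big)\mathcal F^{(n)}.$$
The operator is $n$ plus a locally nilpotent operator defined over $\mathbb Q$. Inverting it completes the induction. ∎

Transposition of partitions exchanges $\varepsilon_1$ and $\varepsilon_2$, so we may write
$$\mathcal F=F_0+\varepsilon F_1+\varepsilon^2F_2+\sigma F_3+O(3).$$

**Proposition 3.4.** *With $V$ as in (7) and $U=V^{\mathrm I}-Kx/2$,*
$$
\log Z_X=\delta F_0\big((V^{\mathrm{II}})''\big)+\tfrac12\delta^2F_0(U',U')+K\,\delta F_1(U')+K^2F_2+c_2(X)F_3.\tag{10}
$$

*Proof.* By §2.3 we may take $X$ toric and $M_j=\sum_a\pm L_{ja}$ with equivariant line bundles $L_{ja}$. At a fixed point of $X$, let the cotangent weights be $\varepsilon_1,\varepsilon_2$ and the fibre weights be $l_{ja}$. The local Todd factor at $\lambda$ is $e^{-|\lambda|\varepsilon/2}/\mathsf n_\lambda$. So localization writes the equivariant version of $Z_X$ as a product, over the fixed points of $X$, of local series with potentials
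$$\sum_{j,a}\pm\varphi_j(x+l_{ja}-\varepsilon/2)-\varepsilon/2=V+U'+(V^{\mathrm{II}})''+\cdots.$$
The classes $K$ and $c_2(X)$ restrict to $\varepsilon$ and $\sigma$. By Lemma 3.3 and localization on $X$, the non-equivariant limit of $\sum\mathcal F/\sigma$ is the integral of the quadratic part of $\mathcal F$. This is (10). ∎

### 3.3. The truncated relation

Put
$$S(x)=\log\operatorname{sh}x+\Big\langle\sum_{s\in\lambda}\log N(x-[s])\Big\rangle=S_0+\varepsilon S_1+\varepsilon^2S_2+\sigma S_3+O(3).$$
Let $\mathcal H$ be the space of holomorphic functions of $u\in\mathbb P^1\setminus\{1\}$ that vanish at $0$ and $\infty$. All coefficients of $S-\log\operatorname{sh}x$ lie in $\mathcal H$. By (4), for $U$ holomorphic near $0$,
$$
\operatorname{Res}\,U\cdot(S-\log\operatorname{sh}x)=\delta\mathcal F(U')+O(2),\tag{11}
$$
with no error term when $U=x$.

Let $C(x)$ be the variation of $S_0(x)$ when $V$ varies in the direction $c\mapsto\operatorname{sh}^{-2}(x-c)$. Taylor expansion of (9) gives $\langle Y^{\pm1}\rangle=\exp(\pm S+\sigma C/2)+O(3)$. Therefore
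$$
\big(e^{S(x+\varepsilon/2)}+Pe^{-S(x-\varepsilon/2)}\big)\,e^{\sigma C/2}\quad\text{is pole-free modulo }O(3).\tag{12}
$$

## 4. The Spectral Curve

### 4.1. Definitions

From now on $V(0)=0$. For small $m,\gamma$ and $z=e^v$ near the unit circle, put
$$x(z)=m+\log(1+\gamma z)+\log(1+\gamma/z).$$
Functions of $x$ thereby become functions of $z$. For a Laurent series $g=\sum g_kz^k$ write
$$g^+=\sum_{k>0}g_kz^k,\qquad g^-=\sum_{k<0}g_kz^k,\qquad \tilde g=g^+-g^-.$$
*Even* and *odd* refer to the involution $z\mapsto1/z$. A prime means $d/dx$, and a subscript $v$ means $d/dv$. We write $\oint$ for $\frac1{2\pi i}\int$ counterclockwise over a circle just inside $|z|=1$. Sums over $k$ below run over $k\ge1$.

Put $y=\gamma^2$ and impose
$$
m+\log(1-y)+V^+(-\gamma)=0,\qquad w=-y\,e^{m-V_0}.\tag{13}
$$
By the implicit function theorem and the symmetry $(\gamma,z)\mapsto(-\gamma,-z)$, these equations define $m$ and $y=-w+\cdots$ as convergent series in $w$. Finally define
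$$
p=-v+\tfrac12(\tilde x+\tilde V),\qquad \rho=\log\frac{\sinh p}{-\sinh v},
$$
$$
W(U)=\oint U\,dp=-U_0+\sum_k kU_k(x_k+V_k).\tag{14}
$$
The function $\sinh p$ is single-valued and odd, so it vanishes at $z=\pm1$. Hence $\rho$ is even and holomorphic near the circle. It vanishes when $\gamma=0$.

### 4.2. Admissible functions

The map $u=e^m(1+\gamma z)(1+\gamma/z)$ identifies the open unit disc with $\mathbb P^1$ minus a short cut near $u=1$. It sends $z=0$ to $\infty$ and $z=-\gamma$ to $0$. The contour of $\operatorname{Res}$ becomes that of $-\oint$. Also
$$
x_v=\frac{2\gamma\sinh v}{1+\gamma^2+2\gamma\cosh v}.\tag{15}
$$

We work with functions of $(\gamma,z)$ which, after multiplication by a power of $\gamma(z^2-1)$, are holomorphic for small $\gamma$ and $z$ near the circle. Such a function is *admissible* if this holomorphy extends over the disc and the function vanishes at $z=0$ and $z=-\gamma$. For $u$ away from $1$, the point $z(u)$ is holomorphic in $\gamma$ and vanishes at $\gamma=0$. So an admissible function has an expansion in $\mathcal H((\gamma))$.

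Write $f\equiv g$ if $f-g$ is odd with at most simple poles at $z=\pm1$. Equivalently, $(f-g)\sinh p$ is even and has no poles near the circle. Even functions without poles are exactly those that descend to holomorphic functions of $x$ near the cut.

**Lemma 4.1.** *Every $f$ satisfies $f\equiv g$ for some admissible $g$. For such a $g$ and any $U(x)$ holomorphic near $0$,*
$$
\operatorname{Res}\,Ug=\oint\tilde Uf^{\rm even}\,dx-\frac12\sum_{\pm}\operatorname{Res}_{z=\pm1}\tilde Uf^{\rm odd}\,dx.\tag{16}
$$

*Proof.* The polar parts of $f$ at $\pm1$ are holomorphic in the open disc. Let $e$ be the even part of the remainder. Then the remainder is $\equiv e_0+2e^+$. We arrange the vanishing at $0$ and $-\gamma$ by adding multiples of the odd functions $\frac{z+1}{z-1}$ and $\frac{z-1}{z+1}$. The relevant determinant is $\pm4\gamma/(1-\gamma^2)$.

The form $g\,dx$ is holomorphic in the open disc, so $\oint(U_0+2U^+)g\,dx=0$. Hence
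$$\operatorname{Res}\,Ug=-\oint Ug\,dx=\oint\tilde Ug\,dx.$$
The form $\tilde Ug^{\rm odd}dx$ is invariant under $z\mapsto1/z$. Its integrals just inside and just outside the circle are therefore opposite, and they differ by its residues at $\pm1$. Finally, $\tilde U$ vanishes at $\pm1$, so $g$ may be replaced by $f$. ∎

### 4.3. Solution of the trace relation

**Proposition 4.2.** *We have $S_0=p+\frac12\log P$. The variation of $S_0$ in the direction $U'$ is $(U^+)'$. Moreover,*
$$C=-\frac1{4x_v^2\sinh^2v},\qquad S_1=-\Big(\rho^++\tfrac12\log(1-z^2)\Big)'.$$
*The odd part of $S_1$ is $\pi_1=-(1+\tilde\rho_v)/(2x_v)$. The series $S_1,S_2,S_3$ are expansions of admissible functions satisfying*
$$S_1\equiv-\tfrac12(\log\sinh p)',\qquad S_3\equiv-\tfrac12C\coth p,$$
$$
S_2\equiv\Big[-\tfrac12(\pi_1\coth p)'-\tfrac1{16}V''\Big]+\Big[-\frac{3p'^2\cosh p}{8\sinh^3p}+\frac{p''\coth^2p}{4}-\frac{p''}8-\frac{\pi_1^2\coth p}2\Big].\tag{17}
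$$
*The first bracket is even and the second is odd.*

*Proof.* We use the following uniqueness principle. If $d\in\mathcal H((\gamma))$ and $d\cdot(\operatorname{sh}x+\gamma(\cdots))$ is pole-free, then $d=0$. Indeed, the lowest coefficient of $d$ would have two zeros and at most one simple pole on $\mathbb P^1$.

At each order in $\varepsilon_1,\varepsilon_2$, the difference of two solutions of (12) is such a $d$. So it suffices to check that the stated functions solve (12). They are holomorphic off the cut, so we need only show that (12) is even in $z$ and has no poles near the circle.

*Order zero.* By (13), the proposed $S_0$ satisfies
$$u^{1/2}e^{S_0}=e^m\gamma z^{-1}(1+\gamma z)e^{V^+(z)}.$$
Divided by $u-1$, this equals $1$ at $z=0$ and at $z=-\gamma$, and it tends to $1$ as $\gamma\to0$ with $u$ fixed. Thus $S_0-\log\operatorname{sh}x\in\gamma\mathcal H[[\gamma]]$. Also $e^{S_0}+Pe^{-S_0}=2\sqrt P\cosh p$ is even and has no poles.

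*Variations.* The linearized relation asks that $(\delta S_0-U'/2)\sinh p+(U'/2)\cosh p$ be pole-free. The function $(U^+)'$ is admissible by (15), and $(U^+)'-U'/2=\tilde U'/2\equiv0$. Hence $\delta S_0=(U^+)'$.

To find $C$ at the point $z$, take $U(c)=u(z)/(u(z)-e^c)$ with $c=x(z_1)$. Its Laurent series is
$$U=-x_v(z)^{-1}\sum_{k\in\mathbb Z}z^{|k|}z_1^k.$$
So $(U^+)'=-zz_1/\big(x_v(z)x_v(z_1)(1-zz_1)^2\big)$. Setting $z_1=z$ gives $C$.

*Higher orders.* Work modulo $O(3)$ and put
$$\mathbf p=\tfrac12\big(S(x+\tfrac\varepsilon2)+S(x-\tfrac\varepsilon2)-\log P\big)=p+\varepsilon S_1+\varepsilon^2\big(S_2+\tfrac18S_0''\big)+\sigma S_3.$$
Up to the even factor $2\sqrt P\,e^{\varepsilon V'/4}$, the expression (12) equals
$$\cosh\mathbf p\cdot\exp(\varepsilon\mathbf p'/2+\sigma C/2).$$
Write this as $\cosh\mathbf q$ with $\mathbf q=p+\varepsilon\pi_1+\varepsilon^2\pi_2+\sigma\pi_3$. It is even and without poles exactly when
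$$\pi_1\equiv0,\qquad\pi_2\equiv-\tfrac12\pi_1^2\coth p,\qquad \pi_3\equiv0.$$
Solving $\log\cosh\mathbf p+\varepsilon\mathbf p'/2+\sigma C/2=\log\cosh\mathbf q$ for $\mathbf p$ gives
$$\mathbf p=\mathbf q-\frac\varepsilon2(\log\sinh\mathbf q)'+\varepsilon^2\Big(-\frac{3p'^2\cosh p}{8\sinh^3p}+\frac{p''\coth^2p}4\Big)-\frac\sigma2C\coth p .$$
Since $S_0''=p''+V''/2$, the three conditions on the $\pi_j$ are the three stated congruences, with $\pi_1$ the odd part of $S_1$. Lemma 4.1 provides admissible solutions. The explicit formula for $S_1$ is admissible, its even part is $-\frac12(\log\sinh p)'$, and its odd part is the stated $\pi_1$. ∎

## 5. Evaluation of the Traces

### 5.1. First order

**Lemma 5.1.** *For $U(0)=0$,*
$$\delta F_0(U'')=W(U),\qquad\delta^2F_0(U',U')=-\sum_k kU_k^2,\qquad\delta F_1(U')=\sum_k(kU_k\rho_k-U_{2k}).$$
*In particular $W(x)=0$.*

*Proof.* By (11) and integration by parts, $\delta F_0(U'')=-\operatorname{Res}\,US_0'=\oint U\,dp$. By (11), (16) and Proposition 4.2, the other two quantities are
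$$\tfrac12\oint\tilde U\,dU\qquad\text{and}\qquad-\tfrac12\oint\tilde U\,(\rho_v+\coth v)\,dv.$$
Expand, using $\coth v=-1-2\sum_k z^{2k}$. ∎

### 5.2. Second order

Put
$$R=\rho(1)+\rho(-1),\qquad G=\log\frac{-y}{w(1-y)^2},\qquad W=W(V).$$
All three vanish at $w=0$.

**Proposition 5.2.** *We have*
$$F_2=-\frac{\rho_0}2-\frac12\sum_kk\rho_k^2+\frac{5R-G-2W}{24},\qquad F_3=\frac{W-R-G}{24}.$$

*Proof.* Both sides of each formula vanish at $w=0$, so we compare their images under $\theta$. By (11), $\theta F_j=\operatorname{Res}\,xS_j$, which we evaluate by (16).

A dot denotes $\theta$ at fixed $z$. At fixed $x$, Proposition 4.2 gives $\theta p=(x^+)'-\frac12=\frac12\tilde x'$. Equivalently,
$$\tilde x_v=2(x_v\dot p-p_v\dot x).\tag{18}$$

*Step 1: local data.* At $z=1$ define
$$\kappa=\frac{2\gamma}{(1+\gamma)^2},\qquad h=e^{\rho(1)},\qquad a=\sum_k k\rho_k,\qquad b=2\sum_k k^2\rho_k,$$
$$\eta=\frac{\dot x(1)}\kappa,\qquad\mu=\theta\log\frac\kappa{h^2}.$$
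The data at $z=-1$ are obtained from $(\gamma,z)\mapsto(-\gamma,-z)$, using the branch of $p$ modulo $\pi i$ that vanishes there. We write $\sum_\pm$ for the sum over the two points.

From (15) and $\sinh p=-e^\rho\sinh v$ we get
$$x_v=\kappa v(1+cv^2+\cdots),\qquad p=-hv(1+\beta v^2+\cdots),$$
with $c=(1-3\kappa)/6$ and $\beta=(1+3b-h^2)/6$. Then (18) gives
$$\tilde x=-2\kappa p\,(\eta+\mu v^2/6+\cdots).$$
These expansions yield the following residues.

| $f$ | $\operatorname{Res}_{z=1}\tilde xf\,dx$ |
|---|---|
| $p''$ | $2\eta h^2$ |
| $p'^2/p^3$ | $-\mu/3-2\eta(4\beta-c)$ |
| $p''/p^2$ | $\mu/3-2\eta(4\beta-c)$ |
| $\pi_1^2/p$ | $-\eta(1+2a)^2/2$ |
| $C\coth p$ | $\mu/12+\eta h^2/6-\eta(1-\kappa)/4$ |

*Step 2: three sums.* We claim that
$$
\sum_\pm\mu=1+\theta G-2\theta R,\qquad\sum_\pm\eta(1-\kappa)=1+\theta G,\qquad\sum_\pm\eta h^2=1+\theta W.\tag{19}
$$
The first holds because the product of the two values of $\kappa$ is $-4y/(1-y)^2$.

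For the second, use $x(\pm1)=m+2\log(1\pm\gamma)$ and $(1-\kappa)/\kappa=\pm(1+\gamma^2)/(2\gamma)$. The sum is then $2\theta\log\frac{\gamma}{1-\gamma^2}=1+\theta G$.

For the third, two integrations by parts give
$$\oint\tilde xV''\,dx=\oint V\,d\tilde x'=2\theta W.\tag{20}$$
The function $S_0''=p''+V''/2$ is admissible, and $\operatorname{Res}\,xS_0''=-\operatorname{Res}\,S_0'=-1$. So (16) reads $-1=\theta W-\sum_\pm\eta h^2$.

*Step 3: the series $F_3$.* The function $C\coth p$ is odd. By (16), the table and (19),
$$\theta F_3=\sum_\pm\Big(\frac\mu{48}+\frac{\eta h^2}{24}-\frac{\eta(1-\kappa)}{16}\Big)=\frac{\theta(W-R-G)}{24}.$$

*Step 4: the odd part of $S_2$.* Near $z=1$, up to a simple pole, the second bracket of (17) is
$$-\frac{3p'^2}{8p^3}+\frac{p''}{4p^2}+\frac{p''}{24}-\frac{\pi_1^2}{2p}.$$
We have $4\beta-c=2b+\frac12(1+\kappa)-\frac23h^2$. So this bracket contributes to (16) the amount
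$$
\sum_\pm\Big(-\frac{5\mu}{48}-\eta\Big[\frac b4+\frac{1+\kappa}{16}-\frac{h^2}{24}+\frac{(1+2a)^2}8\Big]\Big).\tag{21}
$$

*Step 5: the even part of $S_2$.* By (20), the term $-V''/16$ contributes $-\theta W/8$. After integration by parts, the other term contributes
$$I=\oint\tfrac12\tilde x'\coth p\cdot\pi_1\,dx.$$
Here $\frac12\tilde x'\coth p$ is $\theta\log\sinh p$ at fixed $x$. Hence
$$I=-\frac12\oint\Big(\dot\rho-\frac{\dot x}{x_v}(\rho_v+\coth v)\Big)(1+\tilde\rho_v)\,dv.$$

The odd rational function $\dot x/x_v$ has no poles on the $z$-sphere apart from simple ones at $\pm1$. It therefore equals
$$\tfrac12\eta_+\coth\tfrac v2+\tfrac12\eta_-\tanh\tfrac v2.$$
Put $f=\sum_k k\rho_kz^k$ and $\bar f(z)=f(1/z)$, so that $\rho_v=f-\bar f$ and $\tilde\rho_v=f+\bar f$. Inside the circle,
$$\coth\tfrac v2=-1-2\sum_k z^k,\qquad\coth\tfrac v2\,\coth v=1+2\sum_k kz^k.$$
It follows that
$$\oint\coth\tfrac v2\,(\rho_v+\coth v)(1+\tilde\rho_v)\,dv=2a+2a^2+1+b,$$
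and so
$$I=-\frac12\theta\Big(\rho_0+\sum_kk\rho_k^2\Big)+\sum_\pm\frac\eta4(1+2a+2a^2+b).$$

On adding (21), the terms in $a$ and $b$ cancel. We are left with
$$\theta F_2=-\frac12\theta\Big(\rho_0+\sum_kk\rho_k^2\Big)-\frac{\theta W}8+\sum_\pm\Big(-\frac{5\mu}{48}+\frac{\eta(1-\kappa)}{16}+\frac{\eta h^2}{24}\Big).$$
Substituting (19) finishes the proof. ∎

### 5.3. Main Theorem

**Theorem 5.3.** *Let $V,V^{\mathrm I},V^{\mathrm{II}}$ be as in (7), and let $x,\rho,W$ be defined by (13) and (14). Let $D_k\in H^2(X,\mathbb C)$ be the Laurent coefficients of*
$$D(z)=\big(\rho+\tfrac12x\big)K-V^{\mathrm I}(x).$$
*Then*
$$
\log Z_X=W(V^{\mathrm{II}})+\Big(\frac\chi2-\frac{K^2}8\Big)W(V)-\frac\chi2(R+G)+\sum_{k\ge1}\Big(K\cdot D_{2k}-\frac k2D_k^2\Big).\tag{22}
$$

*Proof.* Insert Noether's formula $c_2(X)=12\chi-K^2$ in (10). Since $R=2\rho_0+4\sum_k\rho_{2k}$, Proposition 5.2 gives
$$F_2-F_3=\sum_k\Big(\rho_{2k}-\frac k2\rho_k^2\Big)-\frac W8.$$
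Now use Lemma 5.1 and $D_k=\rho_kK-U_k$. ∎

**Corollary 5.4.** *If every $e^{\varphi_j(x)}$ is a rational function of $u=e^x$, then $Z_X$ is an algebraic function of $w$.*

*Proof.* For $u_0\ne1$, the function $u(z)-u_0$ is a constant times $(1+\gamma_0z)(1+\gamma_0/z)$. Both the constant and $\gamma_0$ are algebraic power series in $\gamma$ and $e^m-1$. So (13) makes $y$ and $e^m$ algebraic in $w$.

Each of $e^x$, $e^{\varphi_j(x)}$ and $e^{2\rho}$ is then a rational function of $z$ with algebraic coefficients. Its logarithm $g$ has $e^{g_0}$ algebraic. For $k\ge1$ it has $g_k=\frac1k\sum_in_ib_i^k$, a finite sum with integers $n_i$ and algebraic functions $b_i$. By (14), the right side of (22) is a finite rational combination of logarithms of algebraic functions. ∎

For example, take $e^{\varphi_1}=(1-\xi u)/(1-\xi)$ with $M_1=M$, and $\varphi_2=-x$ with $M_2=\mathcal O_X$. After rescaling $w$, formula (22) evaluates the two-variable series $\sum w^n\chi(\Lambda_{-\xi}M^{[n]}\otimes E^{-1})$ of [GM] on every surface.

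**Corollary 5.5.** *If the Todd class is omitted from (6), then (22) holds with*
$$x=m+\gamma(z+z^{-1}),\qquad m=\gamma V_1,\qquad w=-\gamma^2e^{-V_0},$$
$$p=-v+\tfrac12\tilde V,\qquad G=V_0,\qquad D=\rho K-V^{\mathrm I},$$
*and with $W(U)=-U_0+\sum_kkU_kV_k$.*

*Proof.* Replace $\varphi_j(x)$ by $\varphi_j(x/\hbar)$ and $(w,\gamma,m)$ by $(\hbar^2w,\hbar\gamma,\hbar m)$. As $\hbar\to0$, only the top degree of $\prod\Phi_j$ survives in (6). The equations (13), divided by $\hbar$ and $\hbar^2$ respectively, are holomorphic at $\hbar=0$. There they become the stated equations, and the other quantities have the stated limits. ∎

## 6. Verlinde and Segre Series

### 6.1. The Verlinde series

**Theorem 6.1.** *Formula (2) holds for every $r\ge2$.*

*Proof.* Take $M=L+(r-1)\mathcal O_X$ and $\varphi=x$. By Riemann–Roch, $Z_X$ is the left side of (1). Here $V=rx$ and $V^{\mathrm I}=(L-rK/2)x$. Equations (13) give
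$$e^m=(1-y)^{-r-1},\qquad w=-y(1-y)^{r^2-1}.$$
Both $W$ terms in (22) vanish, because $W(x)=0$.

From $p=-v+\frac{r+1}2\tilde x$ we get $\rho=\log Q-\frac{r+1}2(x-m)$, where
$$
Q(z)=\frac{(1+\gamma z)^{r+1}-z^2(1+\gamma/z)^{r+1}}{1-z^2},\qquad Q(\pm1)=(1\pm\gamma)^r(1\mp r\gamma).\tag{23}
$$
Thus $R=\log\frac{1-r^2y}{1-y}$ and $G=-(r^2+1)\log(1-y)$.

The function $Q$ is an even Laurent polynomial with top term $-\gamma^{r+1}z^{r-1}$. Put $z_i=\gamma\zeta_i$. The equation defining $\alpha_i$ gives
$$\frac{1+\gamma z_i}{1+\gamma/z_i}=\alpha_i,\qquad z_i^2=\alpha_i^{r+1},\tag{24}$$
so $Q(z_i)=0$. For small $\gamma\neq0$ the $z_i$ are distinct, nonzero and small. Therefore
$$Q=Q_*\prod_{i=1}^{r-1}(1-z_iz)(1-z_i/z),\tag{25}$$
where $Q_*$ is independent of $z$ and tends to $1$ as $\gamma\to0$.

Up to a constant, $D=K\log Q-Lx$. Hence $kD_k=L(-\gamma)^k-K\sum_iz_i^k$, and the last sum in (22) equals
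$$\frac{L^2-LK}2\log(1-y)-LK\sum_i\log(1+\gamma z_i)+K^2\sum_{i\le j}\log(1-z_iz_j).$$
Add $-\frac\chi2(R+G)$ and use $\chi(L)=\frac12(L^2-LK)+\chi$. This gives (1) with $A_r$ and $B_r$ as in (2). ∎

**Example 6.2.** For $r=2$ there is a single root, with $y=\alpha/(1+\alpha)^2$. Then
$$A_2=\frac{1+\alpha}{1+\alpha+\alpha^2}=1-w^2+9w^3+\cdots,\qquad B_2=A_2^{1/2}(1-\alpha^3)=1-\tfrac12w^2+\tfrac{11}2w^3+\cdots.$$
The coefficient of $w^2$ in (1) is $\binom{\chi(L)+1}2-\chi(L^{\otimes2})$. For sufficiently ample $L$ this is, as expected, the number of independent quadrics containing $X$.

### 6.2. The Segre series

Let $\mathcal V_{r,L}(y)$ denote the right side of (1), which is now explicit for every integer $r$. The Segre–Verlinde correspondence of [GM] can be read off from (22) in the following form.

**Corollary 6.3.** *Let $M\in K^0(X)$ have rank $r+1$, and put $w=-y(1-ry)^{r-1}$. Then*
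$$\sum_nw^n\int_{X^{[n]}}c_{2n}(M^{[n]})=\Big(\frac{1-ry}{(1-y)^{r+1}}\Big)^{\chi(M)}(1-y)^{r\chi}\;\mathcal V_{r,\det M}(y).$$

*Proof.* Apply Corollary 5.5 with $\varphi=\log(1+x)$. Write $1+x=c\,(1+gz)(1+g/z)$ and set $y=g^2$. Then $\gamma=cg$ and $V_1=(r+1)g$. The equations of Corollary 5.5 give $c=(1-ry)^{-1}$ and the stated value of $w$.

The functions $p$ and $\rho$, and the classes $D_k$ for $k\ge1$, are those of the Verlinde series with $L=\det M$ and with $g$ in place of $\gamma$. The remaining terms are given by
$$W(\varphi)=\log\frac{1-ry}{(1-y)^{r+1}},\qquad G=-(r+1)\log(1-ry).$$
By Riemann–Roch, the coefficient of $W(\varphi)$ in (22) is $\chi(M)-\frac{r+1}2\chi$. Subtracting the two instances of (22) gives the formula. ∎

The Segre classes of $M^{[n]}$ are the Chern classes of $(-M)^{[n]}$. Hence the universal Segre and Verlinde series are algebraic in every rank, as conjectured in [MOP2].

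## Appendix A. A product identity

**Proposition A.1.** *Formula (3) holds for every $r\ge2$.*

*Proof.* Write $A=A_r$ and
$$\Pi=\prod_{i\le j}(1-z_iz_j),\qquad\Delta=\prod_i(1-z_i^2),\qquad \hat z_i=\frac{z_i+\gamma}{1+\gamma z_i}.$$
By (24), $\alpha_i=z_i/\hat z_i$, $\alpha_i^r=z_i\hat z_i$ and $\hat z_i^2=\alpha_i^{r-1}$. Clearing denominators shows that
$$1-\alpha_i\alpha_j=(1-z_iz_j)\frac{1+z_i/\hat z_j}{1+z_i/\gamma},\qquad1-\alpha_i^r\alpha_j^r=(1-z_iz_j)\frac{1+z_i\hat z_j}{1+\gamma z_i}.$$
By (25), the product of the two fractions over all $i$ is $Q(-\hat z_j)/Q(-\gamma)$. From (23),
$$Q(-\gamma)=(1-y)^r,\qquad\frac{Q(-\hat z_j)}{Q(-\gamma)}=(1+\gamma z_j)^{1-r}\,\frac{1-\alpha_j^{2r}}{1-z_j^2}.$$
Since $\prod_{i,j}(1-z_iz_j)=\Pi^2/\Delta$, we obtain
$$\prod_{i,j}(1-\alpha_i\alpha_j)\prod_{i\ne j}(1-\alpha_i^r\alpha_j^r)=\Pi^4A^{r-1}\Delta^{-3}.\tag{26}$$

It remains to find $\Delta$. Put $\nu=y/\prod_i\alpha_i$. Using (25), compute the square of the top coefficient of $Q$, then $Q(-\gamma)^2$, then $Q(1)Q(-1)$. This gives
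$$Q_*^2=\nu^{r+1},\qquad(1-y)^{2r}=Q_*^2A^{-4}\nu^{1-r},\qquad Q_*^2\Delta^2=(1-y)^r(1-r^2y).$$
The first two equations give $\nu^2=(1-y)^{2r}A^4$. Since $Q_*\to1$, it follows that $Q_*^2=(1-y)^{r(r+1)}A^{2r+2}$. Hence
$$\Delta^2=(1-r^2y)(1-y)^{-r^2}A^{-2r-2}.$$
By (26),, the right side of (3) equals $\Pi^8A^{8r+4}$. By Theorem 6.1 this is $(B_rA_r^{\,r})^8$. ∎
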